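\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{a4wide}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\nL}{\mathfrak{n}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\oX}{\overline{X}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\nor}{\mathrm{nor}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\CT}{CT}
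\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{kor}[thrm]{Corollary}
\theoremstyle{remark}
\newtheorem{bmrk}[thrm]{Remark}
\numberwithin{equation}{section}
\begin{document}
\title[An equivariant Cheeger--M\"uller theorem with cusps]{An equivariant Cheeger--M\"uller theorem for rank one locally symmetric spaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a non-compact locally symmetric space of rank one and finite volume we compare the regularized analytic torsion with the Reidemeister torsion of the Borel--Serre compactification, equivariantly with respect to a finite group of isometries. The difference is computed in closed form. The dimension is arbitrary. The coefficients are any finite-dimensional representation of the Lie group, twisted by any finite-dimensional unitary representation of the lattice, so the continuous spectrum may reach zero. As a consequence we obtain a Cheeger--M\"uller theorem for every non-uniform lattice of rank one, including lattices with torsion and lattices whose cusp groups are not unipotent.
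\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper compares analytic and combinatorial torsion on locally symmetric spaces of rank one with cusps. For hyperbolic manifolds such a comparison was obtained by Pfaff \cite{Pf} and was made explicit by M\"uller and Rochon \cite{MR}. In both papers the dimension is odd, the coefficients are strongly acyclic, the lattice is torsion-free, and its cusp groups are unipotent (in \cite{MR}, up to the centre). We remove all four conditions, and we prove the comparison equivariantly.

The setting is as follows. Let $\tX$ be a symmetric space of non-compact type and rank one, of dimension $d\geq2$ and with maximal sectional curvature $-1$. Let $G$ be a linear Lie group with a homomorphism to the isometry group of $\tX$ which has finite kernel and open image. Examples are $\mathrm{Spin}(d,1)$, $\mathrm{SU}(n,1)$ and the full isometry group. Let $\Gamma\subset G$ be any non-uniform lattice. Let $\Gamma_0$ be a torsion-free normal subgroup of finite index whose cusp groups are unipotent; such subgroups always exist. The finite group $\cG:=\Gamma/\Gamma_0$ acts on the manifold $X:=\Gamma_0\backslash\tX$. Let $\rho$ be a finite-dimensional complex representation of $G$ and let $\alpha$ be a finite-dimensional unitary representation of $\Gamma$. Then $\rho\otimes\alpha$ defines a $\cG$-equivariant flat bundle $E$ over $X$ with a canonical metric. Removing the cusps along invariant horospheres gives a compact manifold $\oX$ with boundary $Z$.

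On closed manifolds the equality of analytic and Reidemeister torsion is the theorem of Cheeger \cite{Ch} and M\"uller \cite{Mu1,Mu2}. Equivariant versions are due to Lott and Rothenberg \cite{LR}, L\"uck \cite{Lu} and Bismut and Zhang \cite{BZ}, and Lipnowski \cite{Li} studied them on compact locally symmetric spaces. In the presence of cusps the analytic torsion is defined by regularized traces \cite{Pa,MP}; for hyperbolic orbifolds see Fedosova \cite{Fe}. Besides \cite{Pf,MR}, there are the comparison theorems of Albin, Rochon and Sher \cite{ARS} and Vertman \cite{Ve}. They assume a Witt condition, which keeps the continuous spectrum away from zero. Calegari and Venkatesh \cite{CV} treat trivial coefficients in dimension three, for the quotient of the torsions of two manifolds with isometric cusps. As far as we know, no equivariant or orbifold version with cusps is in the literature. Such a version is needed to treat a Bianchi group itself, and not only its neat subgroups.

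We now introduce the terms of our formula. Let $\cC$ be the finite-dimensional complex of those $E$-valued forms on $Z$ which are invariant under the unipotent radicals. It is a sum of Lie algebra cochain complexes. We denote its differential by $d_\nL$, its Laplacian by $\Box$, and we put $\cH:=\ker\Box\cong H^*(Z;E)$. The split components of the cuspidal parabolic subgroups act on $\cC$ through a self-adjoint operator $A$, see \eqref{defA}. Its eigenvalues on $\cH$ are given by Kostant's theorem, and in the setting of \cite{Pf} they are the numbers $\lambda_{\rho,k}$ of that paper. We decompose $\cH=\cH_+\oplus\cH_0\oplus\cH_-$ according to the sign of $A$. Let $\deg$ be the degree operator and $\Str$ the supertrace. For $h\in\cG$ put
\begin{align}\label{defc}
c(h):={}&\frac14\Str\bigl(h\,(2\deg+1)\sgn(A)\log|2A|\bigm|\cH_+\oplus\cH_-\bigr)-\frac{\log2}{4}\Str(h\mid\cH_0)\nonumber\\
&-\frac12\Str\bigl(h\arsinh(A\,\Box^{-1/2})\bigm|\im d_\nL^*\bigr).
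\end{align}
Next let $\psi$ be the digamma function and put
\begin{equation}\label{defdelta}
\delta(h):=\frac18\sum_{\Sigma}\chi(\Sigma)\,\tr(h\mid E_\Sigma)\sum_\beta\bigl(2\psi(1)-\psi(\beta)-\psi(1-\beta)\bigr).
\end{equation}
Here $\Sigma$ runs over the even-dimensional components of the fixed point set $\oX{}^h$, and $E_\Sigma$ is a fibre of $E$ over $\Sigma$. The numbers $e^{2\pi i\beta}$, $0<\beta<1$, are the eigenvalues of $h$ on the complexified normal space of $\Sigma$, counted with multiplicity.

The logarithms of all torsions are class functions on $\cG$. The analytic torsion $T_{\reg}(X;E)$ is defined in section \ref{sectr} and the Reidemeister torsions in section \ref{secR}. The torsion $\tau(Z;E)$ refers to the $L^2$-metric on $\cH$. The torsion $\tau_{\Eis}(\oX;E)$ refers to a metric which measures square-integrable harmonic forms by their $L^2$-norm and Eisenstein classes by their leading terms in the cusps. Our main result is the following.

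\begin{thrm}\label{main}
For all $\Gamma$, $\Gamma_0$, $\rho$, $\alpha$ as above and every $h\in\cG$ one has
\[
\log T_{\reg}(X;E)(h)=\log\tau_{\Eis}(\oX;E)(h)-\frac12\log\tau(Z;E)(h)-\delta(h)+c(h).
\]
\end{thrm}

The torsions of the orbifold $O:=\Gamma\backslash\tX$ are by definition those of the $\cG$-invariant subcomplexes. Their logarithms are the mean values over $\cG$. Averaging gives a formula for every lattice.

\begin{kor}\label{orb}
For every non-uniform lattice $\Gamma\subset G$ and all $\rho$, $\alpha$ one has
\[
\log T_{\reg}(O;E)=\log\tau_{\Eis}(\overline O;E)-\frac12\log\tau(\partial\overline O;E)-\frac1{|\cG|}\sum_{h\in\cG}\delta(h)+c_\Gamma,
\]
where $c_\Gamma$ is given by \eqref{defc} with $h=1$ and with $\cC$ replaced by $\cC^\cG$. The sum over $\cG$ vanishes if $\Gamma$ is torsion-free, and also if $d$ is odd and $\Gamma$ preserves the orientation.
\end{kor}

For trivial $\cG$ and $\alpha$, odd-dimensional hyperbolic space and strongly acyclic $\rho$, the torsion $\tau_{\Eis}$ is the one of \cite{Pf}, and Theorem \ref{main} is the formula of \cite{MR}. In particular the torsion of the cusps, which is left unevaluated in \cite{Pf}, does not occur. Some examples are given at the end of the paper. Our result is complete in rank one, but we prove nothing about lattices of higher real rank.

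The proof runs as follows. We cut the De Rham complex along $Z$, but only in the constant terms. This leaves a complex $\sI$ with discrete spectrum, whose Laplacian is the pseudo-Laplacian of Lax--Phillips and Colin de Verdi\`ere \cite{CdV}. The cut changes the resolvent by an operator of finite rank, so its effect on the torsion is the determinant of a finite Dirichlet-to-Neumann matrix. This is an elementary form of the gluing formulas of Burghelea, Friedlander and Kappeler \cite{BFK1}, Vishik \cite{Vi} and Lesch \cite{Le}, and it remains valid without a spectral gap. We then compare $X$ with its double, joined by a long neck. This idea goes back to Hassell \cite{Has} and is also used in \cite{ARS,MR}. Since the constant terms have been cut off first, no small eigenvalues arise, and the limit of a long neck can be taken directly. On the double we apply the theorem of Bismut and Zhang.

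Sections \ref{secpre} to \ref{secR} contain the geometric preparations and the definitions of the torsions. The gluing formula is proved in section \ref{secglue}. In section \ref{secheat} we study the heat kernel on the cusps, and in section \ref{seclim} we compute the torsion of $\sI$. The last section completes the proof of Theorem \ref{main}.

\section{Preliminaries}\label{secpre}
\subsection{}\label{class}
Let $K\subset G$ be the stabilizer of a point $o\in\tX$ and let $\mathfrak g=\mathfrak k\oplus\pL$ be the Cartan decomposition. Fix a unit vector $Y_0\in\pL\cong T_o\tX$. Let $\nL_1$ and $\nL_2$ be the eigenspaces of $\ad Y_0$ for the eigenvalues $1$ and $2$. Let $N$ and $N_2$ be the groups with Lie algebras $\nL=\nL_1\oplus\nL_2$ and $\nL_2$; the group $N_2$ is central in $N$. Let $M$ be the centralizer of $Y_0$ in $K$. We give $\nL$ the inner product induced from $T_o\tX$. In the coordinates $(r,n)\mapsto n\exp(rY_0)o$ the metric of $\tX$ is
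\begin{equation}\label{metric}
dr^2+e^{-2\phi(r)}g_1+e^{-4\phi(r)}g_2
\end{equation}
with $\phi(r)=r$, where $g_j$ is the left-invariant extension of the inner product of $\nL_j$.

One has $\nL_2=0$ exactly for real hyperbolic space. If $\nL_2\neq0$, the classification gives two facts. First, $d$ is even, and the geodesic symmetry at $o$ is induced by an element $k_0$ of the identity component of $K$. Second, an element $m\in M$ either acts through the identity component of the isometry group, or it is an antiholomorphic isometry of a complex hyperbolic space. In the first case $m$ commutes with $k_0$, because $k_0$ centralizes both the identity component of $K$ and the finite kernel of the action. In the second case $m$ acts by $-1$ on $\nL_2$.

\subsection{}
The lattice $\Gamma$ has finitely many cusps. After conjugation, the stabilizer of a cusp is contained in $NM$, and it meets $N$ in a cocompact lattice, which has finite index in it \cite{GR}. Our assumption on $\Gamma_0$ is that its cusp groups lie in the conjugates of $N$. This holds if $\Gamma_0$ is neat, and neat normal subgroups of finite index exist \cite[Theorem 6.11]{Ra}.

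We fix a $\Gamma$-invariant family of small horoballs at the cusps. This gives a $\cG$-invariant height function $r$ on $X$ such that
\[
\{r\geq-1\}=[-1,\infty)\times Z,\qquad \oX=\{r\leq0\}.
\]
Each component of $Z$ has the form $\Gamma_N\backslash N$, where $\Gamma_N$ is the corresponding cusp group of $\Gamma_0$, and the metric is \eqref{metric}. An element $h\in\cG$ which preserves the component is represented by some $\gamma=n_\gamma m\in NM$.

\subsection{}
We fix a $K$-invariant inner product on $V_\rho$ for which $\pL$ acts by self-adjoint operators. On $E=\Gamma_0\backslash(\tX\times V_\rho\otimes V_\alpha)$ we use the fibre metric $g^E$ which at the point $xo$, $x\in G$, is given by $v\mapsto|\rho(x)^{-1}v|$. It is $\cG$-invariant.

\subsection{}
Let $U=\bigoplus_pU^p$ be a finite-dimensional graded $\cG$-module. A \emph{volume} $\mu$ on $U$ consists of a norm $\mu_\pi$ on the line $\bigotimes_p(\det\Hom_\cG(\pi,U^p))^{(-1)^p}$ for each irreducible representation $\pi$ of $\cG$. An invariant inner product defines a volume. For two volumes we put
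\[
\log(\mu/\mu')(h):=\sum_\pi\tr\pi(h)\,\log(\mu_\pi/\mu'_\pi).
\]
If $\mu$ and $\mu'$ come from inner products $\langle S\cdot,\cdot\rangle$ and $\langle\cdot,\cdot\rangle$, this equals $\frac12\Str(h\log S)$. From now on we fix $h$ and omit it as an argument.

A long exact sequence $U_1^p\to U^p\to U_2^p\to U_1^{p+1}$ identifies the lines of $U$, up to sign, with the tensor products of the lines of $U_1$ and $U_2$. Thus volumes on two of the three modules determine one on the third, and we write $\mu=\mu_1\otimes\mu_2$. For filtered complexes these identifications are associative \cite{KM}. We write $\mu^{-1}$ for the volume induced by $\mu$ on the module shifted by one degree.

A finite-dimensional complex $B$ with an invariant inner product induces a volume $\mu_B$ on its cohomology. For a volume $\mu$ on $H^*(B)$ we put $\log\tau(B,\mu):=\log(\mu/\mu_B)$. This is additive in isometric short exact sequences. If $\mu$ is the volume of the harmonic elements, it equals $\frac12\Str(h\log d^*d\mid\im d^*)$.

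\section{The De Rham complex on the cusp}\label{seccusp}
Let $\phi$ be a smooth function on an interval $J$ whose derivatives of positive order are bounded. We give $J\times Z$ the metric \eqref{metric} and $E$ the fibre metric $|\rho(n\exp(\phi(r)Y_0))^{-1}v|$. On $\Lambda^*\nL^*\otimes V_\rho$ consider the self-adjoint operator
\begin{equation}\label{defA}
A:=\rho(Y_0)+\Lambda^*\ad^*(Y_0)+\tfrac12\tr(\ad Y_0\mid\nL),
\end{equation}
where $\ad^*(Y_0)=-j$ on $\nL_j^*$. It commutes with $M$ and with the Lie algebra differential $d_\nL$, hence also with $d_\nL^*$.

In a left-invariant coframe we write an $E$-valued form as $\rho(n)e^{\phi(r)A}u(r,n)$, with $u=u_{\tan}+dr\wedge u_{\nor}$. Both components take values in $\Lambda^*\nL^*\otimes V_\rho\otimes V_\alpha$, and $u(r,\gamma n)=\alpha(\gamma)u(r,n)$ for $\gamma\in\Gamma_N$. The $L^2$-norm of the form is the $L^2$-norm of $u$ for the measure $dr\,dn$. Let $Y_i\in\nL_{j_i}$ be an orthonormal basis of $\nL$, acting by left-invariant vector fields, and let $Y^i$ be the dual basis. Then the exterior derivative is
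\begin{equation}\label{dcusp}
D=dr\wedge(\partial_r+\phi'A)+\sum_ie^{j_i\phi}\,Y^i\wedge Y_i+d_\nL .
\end{equation}
For $\DD:=D+D^*$ it follows that
\begin{equation}\label{weitz}
\DD^2=-\partial_r^2-\sum_ie^{2j_i\phi}Y_i^2+\sum_ie^{j_i\phi}B_i(r)Y_i+B_0(r),
\end{equation}
where the matrices $B_i$ are polynomials in $\phi'$ and $\phi''$. An element $\gamma=n_\gamma m$ acts by
\begin{equation}\label{action}
(\gamma u)(r,n)=\alpha(\gamma)\,m\cdot u(r,m^{-1}n_\gamma^{-1}nm).
\end{equation}

We call $u$ \emph{invariant} if it does not depend on $n$. The invariant forms on $Z$ make up the complex $\cC$. It is the sum over the cusps of the spaces $\Lambda^*\nL^*\otimes V_\rho\otimes V_\alpha^{\Gamma_N}$, and it carries the $L^2$-inner product. The orthogonal projection $\Pi$ onto the invariant forms commutes with $D$ and $D^*$. Let $\sW_\lambda$ be the scalar complex on $J$ with differential $dr\wedge(\partial_r+\lambda\phi')$, and let $\cC_\lambda$ be the $\lambda$-eigenspace of $A$. By \eqref{dcusp}, the invariant forms on $J\times Z$ are the complex $\bigoplus_\lambda\sW_\lambda\otimes\cC_\lambda$.

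We use Hilbert complexes in the sense of \cite{BL}. Such a complex is Fredholm if zero is not in the essential spectrum of its Laplacian, and then its cohomology is represented by harmonic elements.

\begin{lem}\label{garding}
Let $J$ be closed, of length at least one, and let $\phi\geq0$. Suppose that $u$ has compact support, that $\Pi u=0$, and that $u_{\nor}$ vanishes on $\partial J$. Then
\begin{equation}\label{gard}
\int_J\Bigl(\|\partial_ru\|^2+e^{2\phi}\sum_i\|Y_iu\|^2+e^{2\phi}\|u\|^2\Bigr)dr\leq C\bigl(\|\DD u\|^2+\|u\|^2\bigr),
\end{equation}
where $C$ depends on $\phi$ only through bounds for $\phi'$ and $\phi''$. The maximal $L^2$-complex of forms on $J\times Z$ with $\Pi u=0$ is acyclic. Moreover $H^*(Z;E)\cong\cH$.
\end{lem}
\begin{proof}
Integrate \eqref{weitz} by parts and absorb the first order terms. The tangential derivatives do not contribute to the boundary term, since there they pair $u_{\tan}$ with $u_{\nor}$. The rest of the boundary term is $O(\|u|_{\partial J}\|^2)$ and is absorbed by the trace inequality in $r$. On the compact manifold $Z$ one has $\|u\|^2\leq C\sum_i\|Y_iu\|^2$ if $\Pi u=0$. This proves \eqref{gard}.

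The bounded invertible operator $e^{-aA}$ intertwines the complexes for $\phi$ and $\phi+a$. For large $a$, \eqref{gard} gives $\|\DD u\|\geq\|u\|$, so the complex is acyclic. The same argument applies on $Z$.
\end{proof}

Let $\sD(X)$ be the $L^2$-complex of $X$. For $u$ in its domain, $\Pi u_{\tan}$ is locally $H^1$ in $r$ by \eqref{dcusp}. Hence
\[
b:\sD(X)\to\cC,\qquad bu:=\Pi u_{\tan}(0),
\]
is a surjective chain map. It is bounded in the graph norm, and its kernel is dense in $L^2$. The kernel is an orthogonal sum of Hilbert complexes
\[
\ker b=\sI\oplus\sO .
\]
The \emph{cuspidal complex} $\sI$ consists of the forms with $\Pi u=0$ for $r>0$. The complex $\sO$ consists of the invariant forms on $[0,\infty)$ with $u_{\tan}(0)=0$.

Write $\cC=\cH_0\oplus\cC'$ orthogonally, and correspondingly $b=b_0\oplus b'$ and $\sO=\sO_0\oplus\sO'$. Then
\begin{equation}\label{defE}
\ker b_0=\sE\oplus\sO_0,\qquad\ker(b'|_\sE)=\sI\oplus\sO',
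\end{equation}
where $\sE$ consists of the forms whose $\cH_0$-component vanishes for $r>0$.

Next fix a smooth even function $\phi_0$ with $\phi_0(s)=-|s|$ for $|s|\geq1$. For a large integer $R$ put $\phi_R(r):=R+\phi_0(r-R)$. Let $X_R$ be the closed manifold obtained by joining two copies of $\oX$ by the neck $[0,2R]\times Z$, with the metrics defined by $\phi_R$. It agrees with $X$ on $\{r\leq R-1\}$. Evaluation at $r=0$ and $r=2R$ gives a chain map $b:\sD(X_R)\to\cC\oplus\cC$. Its kernel is $\sI_R\oplus\sO_R$, where $\sO_R$ consists of the invariant forms on the neck with $u_{\tan}=0$ at both ends.

\begin{lem}\label{cuspidal}
Extension by zero induces isomorphisms $H^*(\oX,Z;E)\cong H^*(\sI)$ and $H^*(\oX,Z;E)^{\oplus2}\cong H^*(\sI_R)$. For the complexes $\sI$ and $\sI_R$ one has, with $C$ independent of $R$,
\begin{equation}\label{schatten}
\Tr(1+\DD^2)^{-d}\leq C,\qquad \int\|e^{\phi}u\|^2dr\leq C\bigl(\|\DD u\|^2+\|u\|^2\bigr),
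\end{equation}
where the integral extends over the cusps, respectively the neck.
\end{lem}
\begin{proof}
Restriction to $\{r\geq0\}$ maps $\sI$ onto the acyclic complex of Lemma \ref{garding}. Its kernel is the minimal complex of $\oX$, see \cite[section 4]{Le} or \cite[section 12]{Pf}. The same holds for $\sI_R$. This gives the isomorphisms.

On invariant forms $\|\partial_ru\|\leq\|\DD u\|+C\|u\|$. Combine this with \eqref{gard} and with the interior elliptic estimate, using a partition of unity in $r$. We see that $\|\DD u\|^2+\|u\|^2$ dominates both the squared $H^1$-norm on $\oX$ and the left side of \eqref{gard}. This gives the second estimate. For the first one, apply Neumann bracketing to $\oX$ and to the slabs of unit length. On the $l$-th slab from $\oX$ the eigenvalues are at least a constant times $j^2+e^{2l}\nu_i$. Here $j\geq0$, and the $\nu_i$ are the positive eigenvalues of $-\sum Y_i^2$ on $Z$. The sum of $(j^2+e^{2l}\nu_i)^{-d}$ over $i,j,l$ is finite.
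\end{proof}

\section{Regularized traces and torsions}\label{sectr}
Let $\Theta(t)$ be a function which is bounded for $t\geq1$. Suppose that as $t\to0$ it has an asymptotic expansion in powers $t^{j/2}$, $j\in\Z$, and in terms $t^{j/2}\log t$, $j\geq1$. For $z>0$ put
\[
\cL(\Theta;z):=\frac12\frac{d}{ds}\Bigr|_{s=0}\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-tz}\Theta(t)\,dt .
\]
If $\cL(\Theta;z)=a\log z+a'+o(1)$ as $z\to0$, we write $\CT(\Theta):=a'$. A constant function has $\CT=0$. If $\Theta(t)=\Theta_\infty+O(t^{-\epsilon})$ as $t\to\infty$, then
\begin{equation}\label{usual}
\CT(\Theta)=\frac12\frac{d}{ds}\Bigr|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}(\Theta-\Theta_\infty)\,dt+\frac12\int_1^\infty(\Theta-\Theta_\infty)\frac{dt}t .
\end{equation}

For a complex $\sD$ with Laplacian $\Delta=\DD^2$ we put
\[
\Theta_\sD(t):=\Str_{\reg}(h\deg e^{-t\Delta}),\qquad\log T(\sD):=\CT(\Theta_\sD).
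\]
Here $\Str_{\reg}$ is the constant term, as $a\to\infty$, of the supertrace of the operator cut off to $\{r\leq a\}$. For trace class operators it is the ordinary supertrace. We define
\[
\log T_{\reg}(X;E):=\log T(\sD(X)).
\]
The existence of this quantity will be part of the proof. By \eqref{usual}, for $h=1$ it is the regularized torsion of \cite{MP,Pf,MR}.

If $\sD$ is Fredholm, let $\mu_\sD$ be the $L^2$-volume on its cohomology. For any volume $\mu$ on $H^*(\sD)$ put
\[
\log T(\sD,\mu):=\log T(\sD)+\log(\mu/\mu_\sD).
\]
We write $\mu_Z$, $\mu_\pm$, $\mu_0$ for the volumes of $\cH$, $\cH_\pm$, $\cH_0$, and we abbreviate
\[
\log\tau(\cC):=\log\tau(\cC,\mu_Z)=\tfrac12\Str(h\log\Box\mid\im d_\nL^*),\qquad e_\cC:=\Str(h\mid\cC)=\Str(h\mid\cH).
\]

The complexes of invariant forms can be treated explicitly.

\begin{lem}\label{halfline}
One has $\log T(\sO_0)=0$. The complex $\sO'$ is Fredholm, and the connecting homomorphism identifies its cohomology with $\cH_-$, shifted by one degree. Moreover
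\[
\log T(\sO',\mu_-^{-1})+\tfrac12\log\tau(\cC)-\tfrac14e_\cC\log2=c(h).
\]
\end{lem}
\begin{proof}
The Laplacian of $\sW_\lambda$ on $[0,\infty)$ is $-\partial_r^2+\lambda^2$. The boundary condition is $u(0)=0$ in degree zero and $u'(0)=\lambda u(0)$ in degree one. In degree zero the method of images gives the regularized heat trace $-\frac14e^{-t\lambda^2}$. The difference of the two resolvents at $-z$ has rank one and trace $\partial_z\log(\sqrt{\lambda^2+z}+\lambda)$. This is the Laplace transform of $\frac12\erfc(\lambda\sqrt t)$. So in degree one the regularized heat trace is $-\frac14e^{-t\lambda^2}+\frac12\erfc(\lambda\sqrt t)$.

Consider a joint eigenvector of $h$, $A$ and $\Box$ in $\cC^q$. Let $\lambda$ and $\nu$ be the eigenvalues of $A$ and $\Box$. Apart from the eigenvalue of $h$, which we suppress, its contribution to $\Theta_\sO$ is
\[
(-1)^q\Bigl(\tfrac14e^{-t\lambda^2}-\tfrac{q+1}2\erfc(\lambda\sqrt t)\Bigr)e^{-t\nu}.
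\]
With $\omega=\sqrt{\lambda^2+\nu+z}$, its contribution to $\cL(\Theta_\sO;z)$ is therefore
\begin{equation}\label{contrib}
\tfrac12(-1)^q\bigl(-\tfrac12\log\omega+(q+1)\log(\omega+\lambda)\bigr).
\end{equation}
Indeed, both expressions have the same $z$-derivative, and neither has a constant term as $z\to\infty$. On $\cH_0$, \eqref{contrib} is a multiple of $\log z$. On $\cC'$ one has $\lambda^2+\nu>0$, so $\sO'$ is Fredholm.

A coexact vector in degree $q$ and its image under $d_\nL$ together contribute $-\frac12(-1)^q\log(\sqrt{\lambda^2+\nu}+\lambda)$ to the constant term. Adding $\frac14(-1)^q\log\nu$ from $\frac12\log\tau(\cC)$, we get $-\frac12(-1)^q\arsinh(\lambda/\sqrt\nu)$.

A vector in $\cH_+^q$ contributes $\frac12(-1)^q\bigl(-\frac12\log\lambda+(q+1)\log2\lambda\bigr)$.

For a vector $v\in\cH_-^q$ one has $\omega+\lambda\sim z/|2\lambda|$. So it contributes $\frac12(-1)^q\bigl(-\frac12\log|\lambda|-(q+1)\log|2\lambda|\bigr)$. The complex $\sW_\lambda$ has cohomology only if $\lambda<0$, and then in degree one. The class which corresponds to $v$ has squared norm
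\[
\inf\{\|u'+\lambda u\|^2:u(0)=v\}=|2\lambda|\,|v|^2 .
\]
Hence the change of volume adds $\frac12(-1)^q\log|2\lambda|$.

Finally we subtract $\frac14(-1)^q\log2$ for each vector in $\cH^q$. The result is \eqref{defc}.
\end{proof}

\begin{lem}\label{neck}
The cohomology of $\sO_R$ is $\cH$, shifted by one degree, and
\[
\log T(\sO_R,\mu_Z^{-1})=-\log\tau(\cC)+\tfrac12e_\cC\log2 .
\]
Here the connecting homomorphism $\cH\oplus\cH\to H^{*+1}(\sO_R)$ is the difference map.
\end{lem}
\begin{proof}
Consider $\sW_\lambda$ on $[0,2R]$ with relative boundary conditions, and put $I:=\int_0^{2R}e^{2\lambda\phi_R}dr$. Its cohomology lies in degree one and is identified with $\C$ by $u\mapsto\int e^{\lambda\phi_R}u_{\nor}$. The generator has squared norm $1/I$. The zeta-regularized determinant of the Dirichlet Laplacian is $2y(2R)$, where $y$ solves the homogeneous equation with $y(0)=0$ and $y'(0)=1$ \cite{BFK2}. Since $y=e^{-\lambda\phi_R}\int_0^re^{2\lambda\phi_R}$, the determinant is $2I$. So the logarithm of the torsion, taken with respect to the generator, is $\frac12\log2$. The complex $\sW_\lambda$ has Euler characteristic $-1$, and hence
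\[
\Theta_{\sW_\lambda\otimes\cC_\lambda}=\Str(h\mid\cC_\lambda)\,\Theta_{\sW_\lambda}-\Theta_{\cC_\lambda}.
\]
The lemma follows by summing over $\lambda$.
\end{proof}

To localize heat traces we use finite propagation speed as in \cite{CGT}. Let $0<t\leq1$ and $\ell\geq\frac14$. Cutting off the Fourier transform, we write $e^{-tx^2}=f_1(x)+f_2(x)$ with even Schwartz functions such that $\hat f_1$ is supported in $[-\ell,\ell]$ and
\begin{equation}\label{f2}
|f_2(x)|+|f_2'(x)|\leq C_ke^{-\ell^2/20t}(1+|x|)^{-k}\qquad\text{for all }k.
\end{equation}
We extend $r$ by constants to the compact parts of our manifolds. For each of our complexes, multiplication by a bounded Lipschitz function of $r$ preserves the domain of $\DD$, and the norm of the commutator is at most the Lipschitz constant. Thus $e^{is\DD}$ propagates with speed at most one in $r$. Consequently $f_1(\DD)u$ depends only on the part of the complex within $r$-distance $\ell$ of the support of $u$.

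\section{The Reidemeister torsion and the Eisenstein volume}\label{secR}
We begin with the volume on $H^*(\oX;E)$. Let $\cK$ be the space of square-integrable harmonic forms on $X$. Let $\iota^*:H^*(\oX;E)\to\cH$ be the restriction, and put
\[
L:=\cH_0\cap\bigl(\cH_++\iota^*H^*(\oX;E)\bigr).
\]
In Lemma \ref{cohomE} we will show that there is an exact sequence of finite-dimensional spaces
\begin{equation}\label{eisseq}
\dots\to\cK^p\to H^p(\oX;E)\to\cH^p_-\oplus L^p\to\cK^{p+1}\to\dots .
\end{equation}
The first map takes the cohomology class. The second is $\iota^*$ followed by the orthogonal projection. The third vanishes on $L^p$. On $\cH_-^p$ it is the connecting homomorphism to the compactly supported cohomology of $X$, followed by the orthogonal projection to $\cK^{p+1}$. The spaces $\cK$ and $\cH_-\oplus L$ carry $L^2$-inner products, so \eqref{eisseq} defines a volume
\[
\mu_{\Eis}:=\mu_\cK\otimes\mu_-\otimes\mu_L
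\]
on $H^*(\oX;E)$.

In the situation of \cite{Pf} one has $\cK=0$ and $\cH_0=0$. Then $H^*(\oX;E)\cong\cH_-$, and the Eisenstein class attached to $v\in\cH_-$ is mapped to $v$ \cite[section 8]{Pf}. So $\mu_{\Eis}$ is the volume used there, with $Z$ carrying the metric induced from $X$.

An invariant Morse function is called stable if the descending manifold of each critical point is fixed pointwise by the stabilizer of that point. For a finite group acting on a closed manifold, stable functions exist, and they satisfy the Smale condition for a generic invariant metric \cite{BaL}. We choose such a function $f$ on the double of $\oX$, for the group $\cG\times\Z/2$. The descending manifolds form an equivariant cell decomposition in which $\oX$ and $Z$ are subcomplexes.

The cochains with values in $E$ are the sum of the fibres $E_x$ over the critical points $x$. If the index of $x$ is not one, we give $E_x$ its fibre metric. If the index is one, we transport the fibre metrics from the two ends of the cell to $x$ by the flat connection and take their geometric mean. This convention is needed because the eigenbundles of $h$ along a fixed geodesic need not be unimodular. We obtain torsions $\tau(\oX,\mu)$, $\tau(\oX,Z,\mu)$ and $\tau(Z,\mu)$, and we put
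\[
\tau_{\Eis}(\oX;E):=\tau(\oX,\mu_{\Eis}),\qquad\tau(Z;E):=\tau(Z,\mu_Z).
\]
For $h=1$ these are the usual Reidemeister torsions \cite{Mi,Mu2}, because the metric on $\det E$ is flat. The combination which occurs in Theorem \ref{main} does not depend on $f$, as the theorem shows.

We will use the following result.

\begin{thrm}[Bismut--Zhang {\cite[Theorem 0.2]{BZ}}]\label{BZ}
Let $W$ be a closed Riemannian $\cG$-manifold with an equivariant flat bundle $E$, an invariant fibre metric $g^E$ and a stable Morse--Smale function $f$. Let $\tau_f$ be the torsion of the Morse cochain complex, formed with the fibre metrics at all critical points. On $W^h$ put $\eta_h:=\tr(h\,(g^E)^{-1}\nabla g^E)$, and let $\Psi$ be the Mathai--Quillen current of $TW^h$. Then
\[
\log T(\sD(W),\mu)=\log\tau_f(W,\mu)+\frac12\int_{W^h}\eta_h\wedge(\nabla f)^*\Psi-\delta_W(h),
\]
where $\delta_W$ is given by \eqref{defdelta}, with $\Sigma$ running over the components of $W^h$.
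\end{thrm}

In \cite{BZ} the last term is a sum over the critical points in $W^h$. For a stable function the Hessian is positive in the normal directions, and the sum takes the stated form. The integral was studied on compact locally symmetric spaces in \cite{Li}. In our case it is controlled by the next lemma.

\begin{lem}\label{eta}
Let $\Sigma$ be a component of $X_R^h$ with $\dim\Sigma\geq2$. Then $\eta_h=0$ on $\Sigma$. On the part of $\Sigma$ which lies in the neck one has $\tr(h\rho(Y_0))=0$.
\end{lem}
\begin{proof}
First consider a fixed point in $X$. After conjugation it is $o$, and $h$ is represented by some $\gamma\in K$. For $Y\in\pL^\gamma$ one has
\[
\eta_h(Y)=-2\tr\alpha(\gamma)\,\tr(\rho(\gamma)\rho(Y)).
\]
This linear form extends to the centralizer $\mathfrak g^\gamma$ and vanishes on its commutators. Since $\dim\pL^\gamma\geq2$, there is a unit vector $Y'\in\pL^\gamma$ orthogonal to $Y$. The curvature is negative, so $(\ad Y')^2$ is invertible on the orthogonal complement of $Y'$ in $\pL^\gamma$. Thus $Y$ is a commutator in $\mathfrak g^\gamma$, and $\eta_h(Y)=0$. In the cusp this gives $\tr(h\rho(Y_0))=0$.

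On the neck, $(g^E)^{-1}\nabla g^E$ is the sum of $-2\phi_R'\rho(Y_0)\,dr$ and of terms containing $\rho(Y_i)$ or $\rho(Y_i)^*$. The latter shift the eigenvalues of $\rho(Y_0)$, whereas $h$ preserves them. So they do not contribute to the trace.
\end{proof}

\begin{prop}\label{closed}
Let $\mu'$ be a volume on $H^*(\oX,Z;E)$. Let $\mu=\mu'\otimes\mu'\otimes\mu_Z$ be the volume on $H^*(X_R;E)$ defined by the exact sequence of the pair $(X_R,Z)$. Then
\[
\log T(\sD(X_R),\mu)=2\log\tau(\oX,Z,\mu')+\log\tau(Z;E)-2\delta(h).
\]
\end{prop}
\begin{proof}
We identify $X_R$ with the double of $\oX$ by reparametrizing $r$, and we apply Theorem \ref{BZ}. By Lemma \ref{eta} only the one-dimensional components of $X_R^h$ contribute to the integral. They are circles. On them $(\nabla f)^*\Psi$ is $-\frac12$ times the sign of the derivative of $f$. So the integral term equals
\[
\frac14\sum_x\Bigl(\int_x^{x_1}\eta_h+\int_x^{x_2}\eta_h\Bigr),
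\]
where $x$ runs over the critical points of index one on these circles, and $x_1$, $x_2$ are the ends of the cell of $x$.

If the inner products on the fibres $E_x$ are changed by operators $S_x$, the logarithm of the torsion changes by
\[
-\frac12\sum_{hx=x}(-1)^{\operatorname{ind}x}\tr(h\log S_x).
\]
Hence the integral term is exactly the effect of passing to geometric means on the one-cells. On the components of higher dimension this passage has no effect, since $\eta_h=0$ there.

Next we replace the fibre metric of $X_R$ by the doubled fibre metric of $\oX$. The two differ by the exponential of a function of $r$ times $\rho(Y_0)$, supported near the neck. By Lemma \ref{eta} this has no effect on components of dimension at least two, and isolated fixed points do not lie near the neck. On a circle the contributions of the vertices and edges cancel, because each edge contributes the mean of its two ends.

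The resulting cochain complex is an isometric extension of the complex of $Z$ by two copies of the complex of $(\oX,Z)$. This gives the first two terms. The double of a component $\Sigma$ of $\oX{}^h$ has Euler characteristic $2\chi(\Sigma)$ if $\dim\Sigma$ is even, and $0$ otherwise. Thus $\delta_{X_R}=2\delta$.
\end{proof}

\section{A gluing formula of finite rank}\label{secglue}
Let $\sD$ be a Hilbert complex with a unitary action of $\cG$, and let $B$ be a finite-dimensional complex with an invariant inner product. Let $b:\sD\to B$ be a surjective equivariant chain map. Assume that $b$ is bounded in the graph norm and that $\sD':=\ker b$ is densely defined. For $z>0$ define a positive operator $Q(z)=\bigoplus_pQ_p(z)$ on $B$ by
\begin{equation}\label{defQ}
\langle Q(z)v,v\rangle:=\min\{q_z(u):bu=v\},\qquad q_z(u):=\|Du\|^2+z\|u\|^2 .
\end{equation}
We will see that the relative trace
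\[
\Theta_b(t):=\Str\bigl(h\deg(e^{-t\Delta}-e^{-t\Delta'})\bigr)
\]
exists and is bounded. We call $b$ a \emph{cut} if $z^{-1/2}Q(z)\to2$ as $z\to\infty$, and if $\Theta_b$ has an asymptotic expansion in non-negative integral powers of $t$ as $t\to0$.

\begin{prop}\label{krein}
The resolvents of $\Delta$ and $\Delta'$ differ by an operator of finite rank. If $b$ is a cut, there is a constant $a$ such that
\[
\cL(\Theta_b;z)=\tfrac12\Str\bigl(h\log(Q(z)/2)\bigr)+a\log z .
\]
\end{prop}
\begin{proof}
Passing to isotypical components, we may assume that $\cG$ is trivial. Let $P_z:B^p\to\dom D_p$ be the minimizing extension in \eqref{defQ}. Its range is the $q_z$-orthogonal complement of $\dom D_p'$. For $w\in L^2$, the vector $(D_p^*D_p+z)^{-1}w$ represents the functional $\langle\cdot,w\rangle$ with respect to $q_z$. The corresponding vector for $D_p'$ is its $q_z$-orthogonal projection to $\dom D_p'$. This gives Krein's formula
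\[
(D_p^*D_p+z)^{-1}-(D_p'^*D_p'+z)^{-1}=P_zQ_p(z)^{-1}P_z^*.
\]
By minimality $\partial_zQ_p=P_z^*P_z$. So this operator has trace $\varrho_p(z):=\partial_z\log\det Q_p(z)$.

The orthogonal projection onto the graph of $z^{-1/2}D_p$ has the diagonal blocks $z(D_p^*D_p+z)^{-1}$ and $1-z(D_pD_p^*+z)^{-1}$. It differs from the projection for $D_p'$ by a projection of rank $\dim B^p$. Hence the difference of the resolvents of $D_pD_p^*$ and $D_p'D_p'^*$ has finite rank and trace $\varrho_p(z)-z^{-1}\dim B^p$. Now
\[
(\Delta_p+z)^{-1}=(D_p^*D_p+z)^{-1}+(D_{p-1}D_{p-1}^*+z)^{-1}-z^{-1}.
\]
So the difference of the resolvents of $\Delta_p$ and $\Delta_p'$ has finite rank and trace $\varrho_p+\varrho_{p-1}-z^{-1}\dim B^{p-1}$.

For a perturbation of finite rank the spectral shift function $\xi_p$ is bounded. Moreover, if $\varphi$ is a Schwartz function or $\varphi(x)=(x+z)^{-1}$, then $\varphi(\Delta_p)-\varphi(\Delta_p')$ is trace class and
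\begin{equation}\label{ssf}
\Tr\bigl(\varphi(\Delta_p)-\varphi(\Delta_p')\bigr)=\int_0^\infty\varphi'\,\xi_p ,
\end{equation}
see \cite{BY}. Thus $\Theta_b$ is bounded, and for some constant $a'$
\[
\partial_z\cL(\Theta_b;z)=-\frac12\int_0^\infty e^{-tz}\Theta_b(t)\,dt=\frac12\sum_p(-1)^p\varrho_p(z)+\frac{a'}z .
\]
This proves the formula up to an additive constant. As $z\to\infty$, both $\cL(\Theta_b;z)$ and $\log\det(Q_p(z)/2)$ are multiples of $\log z$ up to $o(1)$. So the constant is zero.
\end{proof}

\begin{lem}\label{cuts}
The maps $b:\sD(X_R)\to\cC\oplus\cC$, $b_0:\sD(X)\to\cH_0$ and $b':\sE\to\cC'$ are cuts.
\end{lem}
\begin{proof}
Consider the hypersurface $r=0$; the hypersurface $r=2R$ is treated in the same way. Let $w$ be the component of $\Pi u$ on which the map in question depends. By \eqref{dcusp}, for each $\epsilon>0$,
\[
q_z(u)\geq\int_{-1}^1\bigl((1-\epsilon)|w_{\tan}'|^2+(z-C_\epsilon)|w|^2\bigr)dr .
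\]
Thus $\liminf z^{-1/2}Q(z)\geq2$. A cut-off multiple of $e^{-\sqrt z|r|}v$ gives the opposite bound.

Write $e^{-tx^2}=f_1+f_2$ with $\ell=\frac14$. By \eqref{ssf} and \eqref{f2}, the contribution of $f_2$ to a relative trace is $O(t^\infty)$. The operator $f_1(\DD)-f_1(\DD')$ acts only on the invariant forms near the cut. It is the same as for the complex $\bigoplus_\lambda\sW_\lambda\otimes\cC_\lambda$ on the whole line, cut at $r=0$. By the proof of Lemma \ref{halfline}, the relative heat traces for $\sW_\lambda$ on the line are $\frac12e^{-t\lambda^2}$ in degree zero and $\frac12e^{-t\lambda^2}-1$ in degree one. Tensoring with $\cC_\lambda$ multiplies them by traces of $he^{-t\Box}$. All these functions are power series in $t$.
\end{proof}

We now let $z$ tend to zero. If $\sD'$ is Fredholm, then so is $\sD$, by Proposition \ref{krein}.

\begin{lem}\label{smallz}
Let $\sD'$ be Fredholm and let $B$ have zero differential. Let $\partial:B\to H^{*+1}(\sD')$ be the connecting homomorphism, let $B_0$ be its kernel, and let $\bar b:H^*(\sD)\to B_0$ be induced by $b$. With respect to $B=B_0\oplus B_0^\perp$ one has, as $z\to0$,
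\[
Q(z)=\begin{pmatrix}z(\bar b\bar b^*)^{-1}+O(z^2)&O(z)\\O(z)&\partial^*\partial+O(z)\end{pmatrix}.
\]
The map $H^*(\sD')\to H^*(\sD)$ is a partial isometry.
\end{lem}
\begin{proof}
By duality, $\langle Q(z)^{-1}v,v\rangle=\sup_u|\langle bu,v\rangle|^2/q_z(u)$. The decomposition of $\dom D$ into $\ker D$ and its $L^2$-orthogonal complement is orthogonal for every $q_z$. Since $D$ has closed range, $q_z$ is coercive on the second summand for all $z$ near zero. Therefore
\[
Q(z)^{-1}=z^{-1}\bar b\bar b^*+S(z),
\]
with $S$ analytic near zero. The range of $\bar b\bar b^*$ is $B_0$. Since $Q(z)\leq Q(1)$, the compression of $S(0)$ to $B_0^\perp$ is positive definite. Inverting the block matrix gives the stated form, with lower right entry $Q(0)+O(z)$. Furthermore
\[
\langle Q(0)v,v\rangle=\inf\{\|Du\|^2:bu=v\}=\|\partial v\|^2 .
\]
For the last claim note that $\im D'\subset\im D\subset\ker D'\subset\ker D$. So the map is a quotient map followed by an isometric inclusion.
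\end{proof}

\begin{prop}\label{glue}
Let $b$ be a cut and let $\sD'$ be Fredholm. Then
\[
\CT(\Theta_b)=\log\frac{\mu_\sD}{\mu_{\sD'}\otimes\mu_B}-\frac{\log2}2\Str(h\mid B).
\]
\end{prop}
\begin{proof}
Again let $\cG$ be trivial. By Proposition \ref{krein} we must show that the constant term of $\frac12\sum_p(-1)^p\log\det Q_p(z)$ at $z=0$ is the first term on the right.

Suppose first that $B$ has zero differential. By Lemma \ref{smallz} this constant term is
\[
\tfrac12\Str(\log\partial^*\partial\mid B_0^\perp)-\tfrac12\Str(\log\bar b\bar b^*\mid B_0).
\]
In the long exact sequence, $\partial$ and $\bar b$ are the only maps which need not be partial isometries. So this expression equals $\log(\mu_\sD/\mu_{\sD'}\otimes\mu_B)$.

In general, filter $\sD$ by the subcomplexes $\sD^{(p)}:=b^{-1}(B^{\geq p})$. The quotient $\sD^{(p)}/\sD^{(p+1)}$ is $B^p$ with zero differential. In degree $p$ the differentials of $\sD^{(p)}$ and $\sD^{(p+1)}$ are $D_p$ and $D_p'$. So the operator \eqref{defQ} of this pair is $Q_p(z)$. Apply the first case to each pair and sum over $p$.
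\end{proof}

\section{The heat kernel on the cusp}\label{secheat}
In this section $\phi$ is defined on all of $\R$, and we consider the forms on $\R\times Z$ with $\Pi u=0$. It is convenient to replace $\deg$ by
\[
\deg_0:=\deg-\tfrac d2 .
\]
The group $N_2$ acts on these forms by right translation, and the action commutes with $\DD$. Let $\Pi_2$ be the projection onto the $N_2$-invariant forms. We first show that only these forms matter.

\begin{lem}\label{centre}
Let $J$ be an interval and let $\varphi$ be an even Schwartz function such that $1_J\varphi(\DD)1_J$ is trace class. Then
\[
\Str\bigl(h\deg_0(1-\Pi_2)\,1_J\varphi(\DD)1_J\bigr)=0 .
\]
\end{lem}
\begin{proof}
We may assume that $\nL_2\neq0$. It suffices to consider one cusp which is preserved by $h$. Let $\gamma=n_\gamma m$ represent $h$. We use the alternative from section \ref{class}.

If $m=-1$ on $\nL_2$, then $h$ maps each eigenspace of $N_2$ to the eigenspace of the inverse character. No non-trivial character is fixed, so the trace vanishes.

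Otherwise $m$ preserves the orientation and commutes with $k_0$. For $Y\in\mathfrak g$ one has $\rho(k_0)\rho(Y)\rho(k_0)^{-1}=-\rho(Y)^*$. In the frame $\rho(n\exp(\phi(r)Y_0))$ the connection form of $E$ takes values in $\rho(\mathfrak g)$. Hence the unitary operator $\rho(k_0)$ intertwines the flat connection with its adjoint connection. It follows that $\star\otimes\rho(k_0)$, where $\star$ is the Hodge operator, commutes with $\DD^2$. It also commutes with $h$, $\Pi$, $\Pi_2$ and $1_J$. Since $d$ is even, it preserves the parity of the degree, and it anticommutes with $\deg_0$. So the trace vanishes.
\end{proof}

On each cusp, the $N_2$-invariant forms decompose according to the characters $e^{i\xi}$ of $N$, $\xi\in\nL_1^*$. The multiplicity space of $\xi$ is
\[
V_\alpha^\xi:=\{v\in V_\alpha:\alpha(\gamma)v=e^{i\xi(\gamma)}v\text{ for all }\gamma\in\Gamma_N\}.
\]
It is non-zero only for $\xi$ in finitely many cosets of the lattice dual to the image of $\Gamma_N$ in $\nL_1$. By \eqref{dcusp}, on the $\xi$-component the differential is
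\[
D_\xi=dr\wedge(\partial_r+\phi'A)+ie^\phi\,\xi\wedge{}+d_\nL .
\]
The Laplacian is
\[
\Delta_\xi=-\partial_r^2+e^{2\phi}|\xi|^2+e^\phi B(r,\xi)+B_0(r),
\]
with Hermitian matrices $B$ and $B_0$, where $B$ is linear in $\xi$. Conjugation by $e^{i\pi A}$ transforms $D_\xi$ into $D_{-\xi}$. Therefore $B$ anticommutes with $e^{i\pi A}$.

\begin{lem}\label{FK}
For $0<t\leq1$ the heat kernel of $\Delta_\xi$ at the point $(r,r)$ equals
\[
t^{-1/2}F\bigl(\sqrt t,r,\sqrt t\,e^{\phi(r)}\xi\bigr).
\]
The function $F(\eps,r,w)$ depends on $\phi$ only through $\phi'$. It is smooth in $(\eps,w)\in[0,1]\times\nL_1^*$, and all its derivatives in these variables are rapidly decreasing in $w$, uniformly in $\eps$ and $r$. One has
\[
F(0,r,w)=(4\pi)^{-1/2}e^{-|w|^2},\qquad\partial_\eps F(0,r,w)=-(4\pi)^{-1/2}e^{-|w|^2}B(r,w).
\]
\end{lem}
\begin{proof}
Put $\eps=\sqrt t$ and $w=\eps e^{\phi(r)}\xi$, and use $r+\eps x$ as the variable. Then $t\Delta_\xi=-\partial_x^2+U(x)$, where
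\[
U(x)=k(x)^2|w|^2+\eps k(x)B(r+\eps x,w)+\eps^2B_0(r+\eps x),\qquad k(x)=e^{\phi(r+\eps x)-\phi(r)}.
\]
We have $e^{-C|x|}\leq k(x)\leq e^{C|x|}$ and $U\geq\frac12k^2|w|^2-C$. By the Feynman--Kac formula, $(4\pi)^{1/2}F$ is the expectation of the time-ordered exponential of $-U(\beta_s)$, $0\leq s\leq1$. Here $\beta$ is a Brownian bridge from $0$ to $0$.

Let $\beta^*:=\max|\beta_s|$. By Duhamel's formula, each derivative of this exponential in $(\eps,w)$ is bounded by
\[
Ce^{C\beta^*}(1+|w|)^C\exp\bigl(-\tfrac12e^{-C\beta^*}|w|^2\bigr)\leq C_je^{C_j\beta^*}(1+|w|)^{-j}
\]
for every $j$. Since $\beta^*$ has Gaussian tails, the smoothness and the decay follow. At $\eps=0$ one has $U=|w|^2$ and $\partial_\eps U=2\phi'(r)x|w|^2+B(r,w)$. The term which is linear in $x$ has expectation zero.
\end{proof}

Let $\Delta^\phi$ be the Laplacian on the forms on $\R\times Z$ with $\Pi_2u=u$ and $\Pi u=0$. Let $J=[0,\infty)$ if $\phi(r)=r$, and let $J=[0,2R]$ if $\phi=\phi_R$. By Lemma \ref{FK}, for $t\leq1$,
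\[
\Tr(1_Je^{-t\Delta^\phi}1_J)\leq Ct^{-1/2}\int_J\sum_{\xi\neq0}(\sqrt t\,e^\phi|\xi|)^{-d}\,dr\leq Ct^{-(d+1)/2}.
\]
The left side decreases with $t$. Hence, uniformly in $R$,
\begin{equation}\label{modeltr}
\Tr\bigl(1_J(1+\Delta^\phi)^{-d}1_J\bigr)\leq C .
\end{equation}

\begin{prop}\label{density}
For $t\leq1$ and every subinterval $J'\subset J$ one has
\[
m^\phi_{J'}(t):=\Str(h\deg_01_{J'}e^{-t\Delta^\phi}1_{J'})=t^{-1/2}\int_{J'}S^\phi\bigl(\sqrt t,r,\sqrt t\,e^{\phi(r)}\bigr)\,dr .
\]
The function $S^\phi(\eps,r,y)$ depends on $\phi$ only through $\phi'$. It is smooth in $\eps\in[0,1]$ and has the following properties, uniformly in $\eps$ and $r$.
\begin{enumerate}
\item Each $\eps$-derivative is rapidly decreasing as $y\to\infty$.
\item As $y\to0$, each $\eps$-derivative is a polynomial in $y^{-1}$ of degree less than $d$, up to an error $O(y^\infty)$.
\item $S^\phi$ and $\partial_\eps S^\phi$ vanish at $\eps=0$.
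\end{enumerate}
\end{prop}
\begin{proof}
Only the cusps preserved by $h$ contribute. By \eqref{action}, $\gamma=n_\gamma m$ maps the $\xi$-component to the $m\xi$-component. So the formula holds if $S^\phi$ is the sum over these cusps of
\[
\sum_{\xi=m\xi\neq0}e^{-i\xi(n_\gamma)}\,\tr\bigl(\alpha(\gamma)\mid V_\alpha^\xi\bigr)\,\Str\bigl(m\deg_0F(\eps,r,y\xi)\bigr).
\]
Property (1) follows from Lemma \ref{FK}.

The sum runs over finitely many cosets of a lattice in the fixed space of $m$, with the origin omitted. On each coset the second factor is constant. Let $k<d$ be the dimension of this fixed space. By Poisson summation the sum over a full coset is a multiple of $y^{-k}$, up to $O(y^\infty)$. The omitted term does not depend on $y$. This proves (2).

If the sum is not empty, $m$ fixes both $dr$ and some $\xi\neq0$. Then the polynomial $\det(1-xm)$ on $\R\,dr\oplus\nL^*$ has a double zero at $x=1$. Therefore $\Str(m\deg_0)=0$, and $S^\phi$ vanishes at $\eps=0$. Finally, $B$ anticommutes with $e^{i\pi A}$, while $m$ and $\deg_0$ commute with it. So $\Str(m\deg_0B)=0$, which proves (3).
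\end{proof}

\section{The torsion of the cuspidal complex}\label{seclim}
\begin{prop}\label{limit}
The function $\Theta_\sI$ has a short time expansion of the form required in section \ref{sectr}. For every volume $\mu'$ on $H^*(\oX,Z;E)$ one has
\[
\lim_{R\to\infty}\log T(\sI_R,\mu'\otimes\mu')=2\log T(\sI,\mu').
\]
\end{prop}
\begin{proof}
For $\sI$ and $\sI_R$ the supertrace of $he^{-t\Delta}$ does not depend on $t$. So we may replace $\deg$ by $\deg_0$ without changing the torsions. We denote the resulting functions by $\Theta$ and $\Theta_R$, and we use \eqref{usual}.

\emph{Large time.} Let $\sigma$ be a function of $r$ which equals $1$ for $r\leq R/3$, vanishes for $r\geq2R/3$, and satisfies $0\leq\sigma\leq1$ and $|\sigma'|\leq4/R$. We extend it symmetrically to $X_R$. Let $u$ be a combination of eigenforms with eigenvalues at most $\lambda$, either of $\sI_R$ or of $\sI\oplus\sI$. By \eqref{schatten},
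\[
\|(1-\sigma)u\|\leq C_\lambda e^{-R/3}\|u\|,\qquad\|\DD\sigma u\|\leq\|\DD u\|+4\|u\|/R .
\]
The form $\sigma u$ belongs to both complexes. By the min-max principle the eigenvalues of $\sI_R$ converge to those of $\sI\oplus\sI$, in each degree and each isotypical component. The kernels are isomorphic by Lemma \ref{cuspidal}. So the limits of $\Theta_R$ and $2\Theta$ as $t\to\infty$ agree, and the positive eigenvalues are bounded below uniformly in $R$. By \eqref{schatten} and dominated convergence, the integral over $[1,\infty)$ in \eqref{usual} converges to the required limit.

Let $u$ be a closed form with compact support in the interior of the two copies of $\oX$. By finite propagation speed, $\langle e^{-t\Delta}u,u\rangle$ converges for each $t$ as $R\to\infty$ to its value for $\sI\oplus\sI$. By the uniform gap the same holds for the norm of the harmonic projection of $u$. Hence $\mu_{\sI_R}\to\mu_\sI\otimes\mu_\sI$.

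\emph{Localization for small time.} Let $t\leq1$ and $1\leq a\leq R-2$. We split the traces at $r=a$, and on $X_R$ also at $r=2R-a$. On $\{r\leq a\}$ we compare $\sI_R$ with $\sI$, using $\ell=R-1-a$. On the remaining parts we compare both complexes with the forms on $\R\times Z$, using $\ell=a$, and we apply Lemma \ref{centre} to $f_1$. The contributions of $f_2$ are estimated by \eqref{f2}, \eqref{schatten} and \eqref{modeltr}. We obtain, uniformly in $a$ and $R$,
\begin{equation}\label{loc}
\Theta_R-2\Theta=m^{\phi_R}_{[a,2R-a]}-2m^{\mathrm{id}}_{[a,\infty)}+O\bigl(e^{-a^2/20t}+e^{-(R-1-a)^2/20t}\bigr).
\end{equation}
The function $S^{\mathrm{id}}$ does not depend on $r$. Put
\[
\Phi(\eps,y):=\int_{-2}^2S^{\phi_0}(\eps,s,ye^{\phi_0(s)})\,ds-2\int_{-2}^\infty S^{\mathrm{id}}(\eps,ye^s)\,ds .
\]
For $a=R-2$ the main term of \eqref{loc} is $t^{-1/2}\Phi(\sqrt t,e^R\sqrt t)$. Define the remainder $\mathcal R_R$ by
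\begin{equation}\label{loc2}
\Theta_R(t)-2\Theta(t)=t^{-1/2}\Phi(\sqrt t,e^R\sqrt t)+\mathcal R_R(t).
\end{equation}

For $t\leq e^{-R/2}$ we use \eqref{loc} with $a=R-2$ and get $\mathcal R_R=O(e^{-1/20t})$. For $t\geq e^{-R/2}$ we use \eqref{loc} with $a=R/2$. The error term is then $O(e^{-R})$. On the intervals between the two choices of $a$ one has $\sqrt t\,e^\phi\geq e^{R/4}$. By Proposition \ref{density} (1) their contribution is also $O(e^{-R})$. Thus
\begin{equation}\label{rem}
\int_0^1|\mathcal R_R(t)|\,\frac{dt}t\longrightarrow0\qquad(R\to\infty).
\end{equation}

By Proposition \ref{density}, $\Phi$ is smooth in $\eps$ and vanishes to second order at $\eps=0$. Each $\eps$-derivative of $\Phi$ is rapidly decreasing as $y\to\infty$. As $y\to0$, it is a linear combination of $\log y$ and $1,y^{-1},\dots,y^{1-d}$, up to $O(y^\infty)$.

\emph{The short time expansion.} Fix $R$. The function $\Theta_{\sI_R}=\Theta_{\sD(X_R)}-\Theta_{\sO_R}-\Theta_b$ has an expansion in powers of $t^{1/2}$. This follows from the standard expansions on a closed manifold and on an interval, and from Lemma \ref{cuts}. The first term on the right of \eqref{loc2} has an expansion in which logarithms occur only in the form $t^{j/2}\log t$ with $j\geq1$. Since $\mathcal R_R=O(t^\infty)$, the first assertion follows.

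\emph{The limit for small time.} By Taylor's formula,
\[
\Phi(\eps,y)=\sum_{j=2}^d\eps^j\Phi_j(y)+\eps^{d+1}\widetilde\Phi(\eps,y),\qquad|\widetilde\Phi(\eps,y)|\leq Cy^{1-d}(1+y)^{-2}.
\]
We insert this into \eqref{loc2} and \eqref{usual} and substitute $y=e^R\sqrt t$. The contribution of $\widetilde\Phi$ is bounded by
\[
Ce^{-dR}\int_0^\infty y^{d-1}\cdot y^{1-d}(1+y)^{-2}\,dy=O(e^{-dR}).
\]
For the other terms we have
\[
\int_0^1t^{s-1+(j-1)/2}\Phi_j(e^R\sqrt t)\,dt=2e^{-(2s+j-1)R}\int_0^{e^R}y^{2s+j-2}\Phi_j(y)\,dy .
\]
Since $j\geq2$, the last integral has at most a simple pole at $s=0$. Its residue and its finite part there are bounded as $R\to\infty$. So these terms contribute $O(Re^{-R})$. Together with \eqref{rem}, this shows that the small time parts of $\log T(\sI_R)$ and $2\log T(\sI)$ differ by $o(1)$.
\end{proof}

We can now prove a Cheeger--M\"uller theorem for the cuspidal complex.

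\begin{thrm}\label{CMcusp}
For every volume $\mu'$ on $H^*(\oX,Z;E)$ one has
\[
\log T(\sI,\mu')=\log\tau(\oX,Z,\mu')+\tfrac12\log\tau(Z;E)-\delta(h)-\tfrac12\log\tau(\cC)+\tfrac14e_\cC\log2 .
\]
\end{thrm}
\begin{proof}
The quotient $\sD(X_R)/\sI_R$ is the complex of all invariant forms on the neck. Its cohomology is $\cH$, and the long exact sequence of $\sI_R\subset\sD(X_R)$ is that of the pair $(X_R,Z)$.

The quotient is an extension of $\cC\oplus\cC$ by $\sO_R$. The long exact sequence of this extension is
\[
0\to\cH\to\cH\oplus\cH\to\cH\to0,
\]
with the diagonal map and the difference map. These maps multiply norms by the same factor $\sqrt2$, so the sequence is compatible with the given volumes.

Let $\mu$ be as in Proposition \ref{closed}. Proposition \ref{glue} and Lemma \ref{neck} give
\begin{align*}
\log T(\sD(X_R),\mu)&=\log T(\sI_R,\mu'\otimes\mu')+\log T(\sO_R,\mu_Z^{-1})+2\log\tau(\cC)-e_\cC\log2\\
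&=\log T(\sI_R,\mu'\otimes\mu')+\log\tau(\cC)-\tfrac12e_\cC\log2 .
\end{align*}
Now apply Proposition \ref{closed} to the left side, and let $R\to\infty$ using Proposition \ref{limit}.
\end{proof}

\section{The contribution of the constant terms}\label{secfinal}
It remains to glue $\sO$ back to $\sI$. We do this in the two steps \eqref{defE}. The complex $\sI\oplus\sO'$ is Fredholm by Lemma \ref{cuspidal} and Lemma \ref{halfline}. Hence $\sE$ is Fredholm.

Let $\sE^+$ be the complex obtained from $\sD(X)$ by discarding the $\cH_0$-component on $\{r>0\}$. It has the same Hilbert spaces as $\sE$, but no boundary condition for this component at $r=0$. So $\sE$ is the kernel of $b_0:\sE^+\to\cH_0$. Let $\partial:\cH_0\to H^{*+1}(\sE)$ be the connecting homomorphism.

\begin{lem}\label{cohomE}
The kernel of $\partial$ is $L$, and its cokernel is isometric to $\cK$. The sequence \eqref{eisseq} is exact. Let $\hat\mu$ be the volume on $H^*(\sE)$ defined by the exact sequences
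\[
0\to(L^\perp)^{p-1}\overset\partial\longrightarrow H^p(\sE)\to\cK^p\to0,
\]
where $L^\perp$ is the complement of $L$ in $\cH_0$. Let $\mu'$ be the volume on $H^*(\oX,Z;E)$ with $\mu'\otimes\mu_Z=\mu_{\Eis}$. Then $\hat\mu=\mu'\otimes\mu_+$ with respect to the long exact sequence of $\sI\subset\sE$.
\end{lem}
\begin{proof}
The quotient $\sE/\sI$ is the complex of $\cC'$-valued $L^2$-forms on $[0,\infty)$ without boundary condition. Its cohomology is $\cH_+$, and it is represented by the forms $e^{-rA}v$, $v\in\cH_+$. Restriction to $\oX$ maps the sequence
\[
H^p(\oX,Z;E)\to H^p(\sE)\to\cH_+^p\to H^{p+1}(\oX,Z;E)
\]
to the sequence of the pair $(\oX,Z)$. It is the identity on the relative cohomology and the inclusion on $\cH_+$. We obtain an exact sequence
\begin{equation}\label{wseq}
\dots\to H^p(\sE)\to H^p(\oX;E)\to\cH_-^p\oplus\cH_0^p\to H^{p+1}(\sE)\to\dots .
\end{equation}
Its last map is the connecting homomorphism of the pair, followed by extension by zero. On $\cH_0$ this map is $\partial$. Exactness shows that $\ker\partial=L$.

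The cokernel of $\partial$ is the space of closed forms in $\sE$ modulo $D\sE^+$. It is therefore isometric to the space of closed forms in $\sE$ which are orthogonal to $D\sE^+$. These are precisely the closed and coclosed $L^2$-forms on $X$ whose $\cH_0$-component vanishes for $r>0$. By \eqref{dcusp} the $\cH_0$-component of any element of $\cK$ is constant in $r$. Being square-integrable, it is zero. So the cokernel is $\cK$.

Dividing \eqref{wseq} by the acyclic subcomplex $L^\perp\to\partial L^\perp$ gives \eqref{eisseq}. With respect to \eqref{wseq} we therefore have
\[
\hat\mu\otimes\mu_-\otimes\mu_0=\mu_\cK\otimes\mu_-\otimes\mu_L=\mu_{\Eis}=\mu'\otimes\mu_+\otimes\mu_-\otimes\mu_0 .
\]
This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The heat operators of $\sD(X)$ and $\sI\oplus\sO$ differ by a trace class operator. So the regularized trace on $X$ exists, and
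\begin{equation}\label{sum}
\Theta_{\sD(X)}=\Theta_\sI+\Theta_{\sO'}+\Theta_{\sO_0}+\Theta_{b'}+\Theta_{b_0}.
\end{equation}
Each summand has a short time expansion of the required form, by Proposition \ref{limit}, Lemma \ref{cuts} and the proof of Lemma \ref{halfline}. We know that $\CT(\Theta_{\sO_0})=0$. By Proposition \ref{glue},
\[
\CT(\Theta_{b'})=\log\frac{\mu_\sE}{\mu_\sI\otimes\mu_{\sO'}\otimes\mu_{\cC'}}-\frac{\log2}2\Str(h\mid\cC').
\]

Proposition \ref{glue} does not apply to $b_0$, since $\sO_0$ is not Fredholm if $\cH_0\neq0$. We use Proposition \ref{krein} instead. For $b_0$ the minimum in \eqref{defQ} splits into the minimum over $\sE^+$ and the minimum over the $\cH_0$-valued forms on the half-line. The latter is $\sqrt z\,|v|^2$. Applying Lemma \ref{smallz} to $\sE^+$, we get
\[
Q(z)=\partial^*\partial+\sqrt z+O(z).
\]
On each isotypical component, $\det Q_p(z)$ is therefore asymptotic to a power of $z$ times the determinant of $\partial^*\partial$ on $(L^\perp)^p$. By Proposition \ref{krein} and Lemma \ref{cohomE},
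\begin{align*}
\CT(\Theta_{b_0})&=\tfrac12\Str(h\log\partial^*\partial\mid L^\perp)-\tfrac{\log2}2\Str(h\mid\cH_0)\\
&=\log(\hat\mu/\mu_\sE)-\tfrac{\log2}2\Str(h\mid\cH_0).
\end{align*}
In particular $\log T_{\reg}(X;E)$ exists.

Let $\mu'$ be as in Lemma \ref{cohomE}. The complex $\sE/\sI$ is an extension of $\cC'$ by $\sO'$. The long exact sequence of this extension consists of the inclusion of $\cH_+$ into $\cH_+\oplus\cH_-$ and of the identification of $\cH_-$ with $H^{*+1}(\sO')$. Thus
\[
\hat\mu=\mu'\otimes\mu_-^{-1}\otimes(\mu_+\otimes\mu_-)
\]
with respect to the long exact sequence of $b'$. Adding the constant terms in \eqref{sum}, we obtain
\[
\log T_{\reg}(X;E)=\log T(\sI,\mu')+\log T(\sO',\mu_-^{-1})+\log\tau(\cC)-\tfrac12e_\cC\log2 .
\]
We insert Theorem \ref{CMcusp} and Lemma \ref{halfline}. This gives
\[
\log T_{\reg}(X;E)=\log\tau(\oX,Z,\mu')+\tfrac12\log\tau(Z;E)-\delta(h)+c(h).
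\]
Finally, $\log\tau_{\Eis}(\oX;E)=\log\tau(\oX,Z,\mu')+\log\tau(Z;E)$ by the choice of $\mu'$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orb}]
The mean value of the operators $h\in\cG$ is the projection onto the invariants. So the formula follows by averaging Theorem \ref{main}. One always has $\delta(1)=0$. If $\Gamma$ is torsion-free, the elements $h\neq1$ have no fixed points. If $d$ is odd and $h$ preserves the orientation, all components of $\oX{}^h$ have odd dimension. In both cases $\delta$ vanishes identically.
\end{proof}

We conclude with three examples in dimension three. In all of them $\alpha$ is trivial.

\begin{bmrk}
Let $\Gamma=\Gamma_0\subset\mathrm{SL}_2(\C)$ have $\kappa$ cusps, and let $\rho=\mathrm{Sym}^{2l}$ with $l\geq1$. The eigenvalues of $A$ on $\cH$ are $l+1$, $\pm l$ and $-l-1$, in degrees $0$, $1$ and $2$. On each cusp, the coexact vectors in degrees $0$ and $1$ are indexed by $-l\leq k<l$. On them $\Box=2(l-k)(l+k+1)$, and $A$ equals $k+1$ and $k$ respectively. With $\omega_k=\sqrt{(l+1)^2+l^2-k^2}$ we get
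\[
c(1)=-\kappa\log(2l+2)+\frac\kappa2\sum_{k=-l}^{l-1}\log\frac{\omega_k-k-1}{\omega_{k+1}-k}.
\]
This is $\kappa\log b(l)$, where $b(l)$ is the constant which appears in the introduction of \cite{MR}.
\end{bmrk}

\begin{bmrk}
Let $O$ be any orientable hyperbolic $3$-orbifold of finite volume, for example the quotient by a Bianchi group, and let $\rho$ be trivial. Suppose that $O$ has $\kappa>0$ cusps, of which $\kappa_1$ have a torus as cross-section. Then $\cC=\cH$, and $A$ equals $1$, $0$, $-1$ in degrees $0$, $1$, $2$. Corollary \ref{orb} becomes
\[
\log T_{\reg}(O)=\log\tau_{\Eis}(\overline O)-\tfrac12\log\tau(\partial\overline O)-\bigl(\kappa-\tfrac12\kappa_1\bigr)\log2 .
\]
\end{bmrk}

\begin{bmrk}
Let $h$ be an orientation-reversing involution of an orientable hyperbolic $3$-manifold $X$, and let $\rho$ be trivial. Suppose that $h$ preserves $\kappa_h$ cusps and that its fixed point set consists of a surface $\Sigma$ and of $n_0$ isolated points. Since $\psi(1)-\psi(\frac12)=2\log2$, we get
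\[
\delta(h)=\tfrac12\bigl(\chi(\Sigma)+3n_0\bigr)\log2,\qquad c(h)=\tfrac32\kappa_h\log2 .
\]
\end{bmrk}

\end{document}
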